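# Coarse maximal amenable subalgebras of II₁ factors

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every diffuse, separable, amenable tracial von Neumann algebra embeds as a coarse, maximal amenable subalgebra of every non-amenable separable II₁ factor $M$. In particular, $M$ contains a maximal amenable MASA. This answers a question raised by Popa in 1983 and strengthens his coarse decomposition theorem. The embedding can be taken coarse with respect to, and exactly orthogonal to, any given $Q\subset M$ with $M\not\prec_M Q$. When $M$ is hyperfinite, the construction gives a coarse subfactor that is a maximal von Neumann subalgebra.

## 1. Introduction

Two features of an amenable subalgebra $B$ of a II₁ factor $M$ are basic to the analysis of $M$: the structure of $L^2M$ as a $B$-bimodule, and the amenable algebras that contain $B$. Popa showed in [P18] that the first can always be made as random as possible, since every separable II₁ factor contains a coarse copy of the hyperfinite II₁ factor $R$. His construction says nothing about the second.

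We show here that both can be controlled at once, for any diffuse amenable $B$. We also make the approximate orthogonality of [P18] exact.

**1.1. Theorem.** *Let $M$ be a separable II₁ factor, $P\subset M$ an irreducible subfactor, $Q\subset M$ a von Neumann subalgebra with $P\not\prec_M Q$, and $\varepsilon>0$. Every diffuse, separable, amenable tracial von Neumann algebra $B$ has a trace preserving embedding $B\subset P$ with the following properties.*

*1° $L^2M\ominus L^2B\simeq (L^2B\overline\otimes L^2B^{op})^{\oplus\infty}$ as $B$-bimodules, and $B,Q$ is a coarse pair.*

*2° $\|E_Q(b)\|_2\le\varepsilon\|b\|_1$ for all $b\in B\ominus\mathbb C$. Moreover, there is a unitary $u\in M$ with $\|u-1\|_2\le\varepsilon$ and $u^*Bu\perp Q$.*

*3° If $P$ is non-amenable, then $B$ is maximal amenable in $P$. If $P$ is amenable and $B\simeq R$, then $B$ is a maximal proper von Neumann subalgebra of $P$.*

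As in [P18], $B\subset M$ is *coarse* if left and right multiplication on $L^2M\ominus L^2B$ extend to a normal representation of $B\overline\otimes B^{op}$. The pair $B,Q$ is *coarse* if $L^2M$ is in the same way a normal $B\overline\otimes Q^{op}$-module. Coarse subalgebras are mixing and strongly malnormal (2.6.3 in [P18]). We write $B\perp Q$ when $E_Q(b)=\tau(b)1$ for all $b\in B$.

Theorem 1.1 of [P18] follows from the case $B=R$ of 1° and the first half of 2°. That theorem was extended in another direction, to general bimodules, by Fernández Quero, Ioana and Tan [FIT26]. The new conclusions here are 3° and the exact orthogonality. Taking $P=M$, they give the next two results.

**1.2. Corollary.** *Let $M$ be a non-amenable separable II₁ factor. Every diffuse, separable, amenable tracial von Neumann algebra is isomorphic to a coarse, maximal amenable subalgebra of $M$. In particular, $M$ has a maximal amenable MASA. Thus a separable II₁ factor is hyperfinite if and only if each of its self-adjoint elements lies in a hyperfinite subfactor.*

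Kadison asked whether every self-adjoint element of a II₁ factor lies in a hyperfinite subfactor. Popa gave a negative answer in [P83], by proving that the generator MASAs of the free group factors are maximal amenable. He then asked whether every diffuse finite amenable algebra occurs as a maximal amenable subalgebra of every non-hyperfinite II₁ factor; see [Sh06], and 6.1 in [F07], where the abelian case is recorded as open. For $B=R$, without coarseness, this follows from [P81] and Zorn's lemma. Maximal amenable MASAs were known in factors with additional structure, such as free products, their tensor products, and certain group factors ([Ge96], [Sh06], [BoC15]). Corollary 1.2 answers the question for all separable factors.

**1.3. Corollary.** *Let $M$ be a separable II₁ factor and $Q\subset M$ a von Neumann subalgebra with $M\not\prec_M Q$, for instance an irreducible subfactor of infinite index. There is a coarse hyperfinite subfactor $R\subset M$, coarse with respect to $Q$, such that $R\perp Q$ and no amenable algebra lies strictly between $R$ and $M$. In particular, every countable amenable group has a copy $\{u_g\}\subset M$ of its left regular representation with $E_Q(u_g)=0$ for all $g\ne e$.*

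This solves, with $\varepsilon=0$, the problem in Remark 4.5.1° of [P18], which asks for $\|E_Q(b)\|\le\varepsilon\|b\|$ on $R\ominus\mathbb C$. Exact orthogonality was known in the ultrapower [P17]. In $M$ itself, Bisch and Cáceres [BiC26] recently proved, for subfactors $Q$, that every positive contraction of $Q$ is the expectation of a projection. This gives two-dimensional algebras orthogonal to $Q$. For earlier examples of maximal von Neumann subalgebras, arising from groups and their actions, see [JS21].

The main new ingredient is a uniform version of non-amenability. Connes' theorem [C76] gives the inequality below with $k$ depending on the factor.

**1.4. Theorem.** *For every $\varepsilon>0$ there is $k=k(\varepsilon)$ such that every non-amenable separable II₁ factor contains unitaries $w_1,\dots,w_k$ with $\|\sum_l w_l\otimes\overline{w_l}\|_{\min}\le\varepsilon k$.*

Following the iterative strategy of [P81] and [P18], we build $B$ from finite dimensional algebras, each nearly independent of what came before. An element of an amenable extension of $B$ is always close to a finite dimensional algebra $C$ containing the current stage. We encode the unitaries of Theorem 1.4 in the next stage, so that every amenable algebra containing that stage is nearly orthogonal to the element. The encoding uses a matrix algebra whose size depends on $k$, and the $w_l$ must commute with this matrix algebra. This is why $k$ must not depend on the factor. Detecting maximal amenability by minimal tensor norms is related to the arguments of [BoC15] and [O15].

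Section 2 contains preliminaries, and Section 3 the proof of Theorem 1.4. In Section 4 we correct approximate orthogonality to exact orthogonality. Section 5 provides the steps of the iteration, which is carried out in Section 6.

## 2. Some preliminaries

All von Neumann algebras are tracial and separable, and subalgebras are unital unless stated otherwise. We write $(M)_1$ for the unit ball, and $M\ominus D$ for the kernel of $E_D$. Amenable algebras are approximately finite dimensional by [C76]. For standard facts we refer to [AP17].

**2.1. Finite dimensional subalgebras.** A finite dimensional tracial algebra has a trace preserving embedding into any II₁ factor, unique up to unitary conjugacy. Hence such an embedding extends to any larger finite dimensional tracial algebra, and its range lies in a hyperfinite subfactor.

**2.1.1. Lemma.** *If $N$ is amenable and $D\subset N$ is finite dimensional, then $N$ is generated by an increasing sequence of finite dimensional subalgebras containing $D$.*

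*Proof.* Compressing by a sum of minimal projections of $D$, one from each summand, reduces us to abelian $D$. Write $N=(\bigcup_m C_m)''$, with $C_m$ finite dimensional and increasing. Choose matrix units so that those of $C_m$ are sums of those of $C_{m+1}$. The diagonals generate a MASA $A$ normalized by all these matrix units. Any finite partition of unity in $N$ is unitarily conjugate to one in $A$ [K84], so we may assume $D\subset A$. Then each $C_m\vee D$ is finite dimensional. ∎

**2.2. Intertwining and local quantization.** For $P_0\subset pMp$, the condition $P_0\not\prec_MQ$ means the following (Section 2 in [P03]): for every finite $Y\subset M$ and $\delta>0$ there is $u\in\mathcal U(P_0)$ with $\|E_Q(yuy')\|_2<\delta$ for all $y,y'\in Y$. This condition passes to corners and to subalgebras of finite index. If it fails, a corner of $P_0$ embeds into a corner of $Q$.

Let $P\subset M$ be an irreducible inclusion of II₁ factors and $C\subset P$ a finite dimensional subalgebra. Then $C'\cap P$ is isomorphic to a finite direct sum of corners of $P$, and $(C'\cap P)'\cap M=C$. We use Popa's local quantization principle (A.1 in [P94]; see 3.2 in [FIT26] for this form). For every finite $X\subset M\ominus C$ and $\delta>0$, there is a finite partition of unity $\{p_i\}\subset C'\cap P$ with
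$$\Big\|\sum_i p_ixp_i\Big\|_2<\delta,\qquad x\in X.\tag{2.1}$$
Refining the partition preserves (2.1), so the $p_i$ can be taken of arbitrarily small trace.

**2.3. Minimal tensor norms.** Norms on $P\otimes\overline P$ are minimal tensor norms. They can be computed by letting $x\otimes\overline y$ act on the Hilbert–Schmidt operators on $L^2P$ as $\xi\mapsto x\xi y^*$. Haagerup's Cauchy–Schwarz inequality [H85] states that
$$\Big\|\sum x_i\otimes\overline{y_i}\Big\|\le\Big\|\sum x_i\otimes\overline{x_i}\Big\|^{1/2}\Big\|\sum y_i\otimes\overline{y_i}\Big\|^{1/2}.\tag{2.2}$$
If $N\subset P$ is amenable, then by [C76] the formula
$$\varphi_N(x\otimes\overline y)=\tau\big(E_N(x)E_N(y)^*\big)$$
defines a state on $P\otimes_{\min}\overline P$.

For finite dimensional $D\subset P$, let $p_D$ be the projection $\int_{\mathcal U(D)}u\otimes\overline u\,du$. If $D\subset N$, then $\varphi_N(p_D)=1$. If $D\simeq\mathbb M_n(\mathbb C)$ has orthonormal basis $\{d_j\}$, then
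$$p_D=n^{-2}\sum_jd_j\otimes\overline{d_j},\qquad p_D(d_i\otimes\overline{d_j})p_D=\delta_{ij}\,p_D.$$

We also need quantum expanders ([Ha07], [Pi14]). For every $\alpha>0$ there is $k_0(\alpha)$ such that, for all large $n$, the algebra $D=\mathbb M_n(\mathbb C)$ contains unitaries $u_1,\dots,u_{k_0}$ with
$$\Big\|\frac1{k_0}\sum_iu_i\otimes\overline{u_i}-p_D\Big\|\le\alpha.\tag{2.3}$$

**2.4. Densities.** For finite dimensional $D\subset M$ and $x,y\in M$, let $h_D(x,y)\in D\otimes D^{op}$ be the density, with respect to $\tilde\tau=\tau\otimes\tau$, of the functional $a\otimes b^{op}\mapsto\tau(y^*axb)$. It is sesquilinear in $(x,y)$. Since this is a vector functional,
$$\|h_D(x,y)\|_1\le\|x\|_2\|y\|_2.\tag{2.4}$$
If $D\subset D_1$, then $h_D$ is the conditional expectation of $h_{D_1}$.

**2.5. Generic sequences.** The next lemma extends Lemma 3.1 of [P18] to non-factorial $C$. Its proof uses local quantization and averaging over phases, as in [FIT26] and [Je26].

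**2.5.1. Lemma.** *Let $P\subset M$ be irreducible, $P\not\prec_MQ$, and $C\subset P$ finite dimensional. There are unitaries $v_n\in C'\cap P$ such that, for all $x,x_i\in M\ominus C$ and $y,y'\in M$:*

*(a) $\|E_Q(yv_nxv_n^*y')\|_2\to0$ and $\|E_Q(yv_ny')\|_2\to0$;*

*(b) $\tau(v_nx_1v_n^*x_2v_nx_3v_n^*x_4)\to0$.*

We call such a sequence *generic over $C$*. From (a) we also get

*(c) $\tau(v_nyv_n^*y')\to\tau(E_C(y)y')$ for all $y,y'\in M$.*

*Proof.* By separability, it suffices to make these quantities small on finite self-adjoint sets $X\subset(M\ominus C)_1$ and $Y\subset(M)_1$. Choose $p_1,\dots,p_m$ as in (2.1), each of trace at most $\delta$. By 2.2, we can successively choose unitaries $u_i\in p_i(C'\cap P)p_i$ such that, for $x\in X$, $y,y'\in Y$ and $j<i$,
$$\|E_Q(yu_iy')\|_2\le\delta/m,\qquad\|E_Q(yu_ixu_j^*y')\|_2\le\delta/m^2.$$
Taking adjoints gives the second inequality for all $j\ne i$. For any $\theta\in\mathbb T^m$, the unitary $v=\sum_i\theta_iu_i$ then makes the quantities in (a) at most $2\delta$.

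In (b), replace each $x_r$ by $x_r'=x_r-\sum_ip_ix_rp_i$, which has norm at most 2. This costs at most $15\delta$. The resulting trace is
$$f(\theta)=\sum\theta_i\overline{\theta_j}\theta_k\overline{\theta_l}\,\gamma_{ijkl},\qquad\gamma_{ijkl}=\tau(u_ix_1'u_j^*x_2'u_kx_3'u_l^*x_4').$$
Here $\gamma_{ijkl}=0$ unless $\{i,k\}\cap\{j,l\}=\emptyset$, so each character of $\mathbb T^m$ occurs at most four times. Moreover,
$$|\gamma_{ijkl}|\le\|u_ix_1'u_j^*x_2'p_k\|_2\,\|u_kx_3'u_l^*x_4'p_i\|_2.$$
The squares of the second factor, summed over $l$, give at most $16\tau(p_k)\le16\delta$. The squares of the first, summed over $i,j,k$, give at most 16. Hence $\int|f|^2d\theta\le1024\,\delta$. Summing over the $|X|^4$ choices of $x_1,\dots,x_4$ and taking $\delta$ small, we find a $\theta$ that works for all of them. ∎

## 3. Uniform non-amenability

We first find one matrix algebra and one unitary that witness non-amenability. We then convert them into a bounded number of unitaries.

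**3.1. Lemma.** *Let $M$ be a non-amenable II₁ factor and $\delta>0$. There are a matrix subfactor $D\subset M$ and a unitary $x\in M$ such that $\|E_C(x)\|_2\le\delta$ for every finite dimensional $C$ with $D\subset C\subset M$.*

*Proof.* Suppose not, and let $(x_n)$ be $\|\cdot\|_2$-dense in $\mathcal U(M)$. Given a matrix subfactor $D_n$, there is a finite dimensional $C\supset D_n$ with $\|E_C(x_n)\|_2>\delta$. Since $C$ lies in a hyperfinite subfactor, there is also a matrix subfactor $D_{n+1}\supset D_n$ with $\|E_{D_{n+1}}(x_n)\|_2>\delta$. The amenable algebra $N=(\bigcup_nD_n)''$ then satisfies $\|E_N(u)\|_2\ge\delta$ for all $u\in\mathcal U(M)$. Thus $M\prec_MN$, and $M$ is amenable, a contradiction. ∎

The next lemma combines a Cheeger type level set argument, as in [C76], with Popa's construction of local matrix algebras [P86]. For a non-unital subalgebra $C$, we write $E_C$ for the orthogonal projection onto $C$.

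**3.2. Lemma.** *Let $x_1,\dots,x_m$ lie in a II₁ factor $M_0$, with $\sum x_j^*x_j\le1$ and $\sum x_jx_j^*\le1$. If $\|\sum x_j\otimes\overline{x_j}\|>\alpha$, then there is a matrix algebra $C\subset M_0$, with unit $f\neq0$ possibly different from 1, such that*
$$\sum_j\|E_C(x_j)\|_2^2\ge\frac{\alpha^2}{32}\tau(f).$$

*Proof.* The map $T\xi=\sum x_j\xi x_j^*$ on Hilbert–Schmidt operators preserves positivity. Its norm is therefore computed on self-adjoint $\xi,\eta$, for which $|\langle T\xi,\eta\rangle|\le\langle T|\xi|,|\eta|\rangle$. So $\langle T\xi,\eta\rangle>\alpha$ for some positive unit vectors $\xi,\eta$. Normalizing $\xi+\eta$ gives a positive unit vector $\zeta$ with $\langle T\zeta,\zeta\rangle>\alpha/4$. By approximation, we may assume that $\zeta$ has finite rank, with eigenvalues $\lambda_s>0$ and orthonormal eigenvectors $y_s\in M_0$.

The matrix $\nu_{st}=\sum_j|\tau(y_s^*x_jy_t)|^2$ has row and column sums at most 1. Since $\lambda_s\lambda_t=\min(\lambda_s,\lambda_t)\max(\lambda_s,\lambda_t)$ and $\sum\lambda_s^2=1$, we get
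$$\frac\alpha4<\sum_{s,t}\nu_{st}\lambda_s\lambda_t\le\sqrt2\Big(\sum_{s,t}\nu_{st}\min(\lambda_s^2,\lambda_t^2)\Big)^{1/2}.$$
With $I_\theta=\{s:\lambda_s^2>\theta\}$, this says that
$$\int_0^\infty\sum_{s,t\in I_\theta}\nu_{st}\,d\theta>\frac{\alpha^2}{32}\int_0^\infty|I_\theta|\,d\theta.$$
Hence some nonempty set $I$ satisfies $\sum_{s,t\in I}\nu_{st}>\alpha^2|I|/32$.

Let $\beta>0$. By (2.1), there is a projection $q\ne0$, with $\tau(q)\le1/|I|$, such that $\|qzq-\tau(z)q\|_2\le\beta\|q\|_2$ for all $z$ of the form $y_s^*y_t$ or $y_s^*x_jy_t$. Take the polar part of the row $(y_sq)_{s\in I}$, and complete it to a partial isometry with initial projection $1\otimes q$. Its entries $v_s$ satisfy
$$v_s^*v_t=\delta_{st}q,\qquad\|v_s-y_sq\|_2\le|I|\beta\|q\|_2.$$
The matrix algebra $C=\operatorname{sp}\{v_sv_t^*\}$ has unit $f$ of trace $|I|\tau(q)$, and
$$\sum_j\|E_C(x_j)\|_2^2=\frac1{\tau(q)}\sum_{j,s,t}|\tau(v_s^*x_jv_t)|^2=\tau(q)\Big(\sum_{s,t\in I}\nu_{st}+O(\beta)\Big).$$
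Taking $\beta$ small finishes the proof. ∎

*Proof of Theorem 1.4.* Let $\alpha=1/m$, with $m\ge2$. Take $D,x$ from Lemma 3.1 for $\delta^2=\alpha^3/32$. Enlarging $D$ preserves that conclusion, so we may assume (2.3) holds in $D$. Write $M=D\otimes M_0$ and $x=\sum_jd_j\otimes x_j$, with $\{d_j\}$ an orthonormal basis of $D$. Then $\sum x_j^*x_j=\sum x_jx_j^*=1$.

Choose a maximal family of matrix algebras $C_i\subset M_0$, with mutually orthogonal units $f_i$, each satisfying the conclusion of Lemma 3.2. Any finitely many of them generate, together with $D$, a finite dimensional algebra. By the choice of $D$ and $x$, the projection $f=\sum f_i$ therefore satisfies $\tau(f)\le32\delta^2/\alpha^2=\alpha$. Put $e=1-f$. Maximality and Lemma 3.2, applied in $eM_0e$, give
$$\Big\|\sum_jex_je\otimes\overline{ex_je}\Big\|\le\alpha.$$

Let $U=k_0^{-1}\sum u_i\otimes\overline{u_i}$ be as in (2.3), and put $T=U(x\otimes\overline x)U$. Then $T$ is an average of $k_0^2$ terms $w\otimes\overline w$ with $w$ unitary. It lies within $2\alpha$ of
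$$p_D(x\otimes\overline x)p_D=p_D\otimes\sum_jx_j\otimes\overline{x_j}.$$
So $\|ETE\|\le3\alpha$ for $E=e\otimes\overline e$. For unit vectors $\xi,\eta$ it follows that
$$|\langle T\xi,\eta\rangle|\le3\alpha+\|(1-E)\xi\|+\|(1-E)\eta\|.$$

Choose unitaries $t_1,\dots,t_m\in M$ such that the projections $t_ift_i^*$ are mutually orthogonal. Since $1-E\le f\otimes1+1\otimes\overline f$, the average of the conjugates of $1-E$ by the $t_i\otimes\overline{t_i}$ is at most $2\alpha$. The corresponding average of conjugates of $T$ thus has norm at most $3\alpha+2\sqrt{2\alpha}$. It is an average of $k=mk_0(\alpha)^2$ terms $w\otimes\overline w$, and $k$ depends only on $\alpha$. ∎

By (2.2), Theorem 1.4 holds with the same $k$ in any finite direct sum of non-amenable II₁ factors: take the direct sums of the unitaries.

## 4. Exact orthogonality

The proof below removes errors by adding weakly null perturbations, in the spirit of Nash's iteration [N54].

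**4.1. Lemma.** *Let $D$ be a finite dimensional tracial algebra and $\varepsilon>0$. There is $0<\eta(D,\varepsilon)\le\varepsilon/\dim D$, depending only on $\varepsilon$ and the isomorphism class of $(D,\tau)$, with the following property. Let $D,Q$ be subalgebras of a II₁ factor $M$, with $M\not\prec_MQ$. If $u\in\mathcal U(M)$ satisfies*
$$\|E_Q(u^*du)\|_2\le2\eta(D,\varepsilon)\|d\|_1,\qquad d\in D\ominus\mathbb C,$$
*then there is $u'\in\mathcal U(M)$ with $\|u'-u\|_2\le\varepsilon$ and $u'^*Du'\perp Q$.*

*Proof.* Let $1,d_1,\dots,d_r$ be a self-adjoint orthonormal basis of $D$, and let $\kappa=\max_j\|d_j\|$. Put
$$\Delta(x)=\sum_j\|E_Q(x^*d_jx)\|_2,\qquad Z=\{x\in(M)_1:\Delta(x)=0\}.$$
The set $Z$ is $\|\cdot\|_2$-closed, and we seek a unitary in $Z$ near $u$.

Let $(v_n)\subset M$ be generic over $\mathbb C$. For $a,b\in M$, the elements $y_n=av_n^*b$ tend weakly to 0. By 2.5.1(a), for all $x,d\in M$,
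$$E_Q\big((x+y_n)^*d(x+y_n)\big)\longrightarrow E_Q(x^*dx)+\tau(a^*da)E_Q(b^*b)\quad\text{in }\|\cdot\|_2.\tag{4.1}$$

*Fact 1. There is $\Lambda$, depending only on $D$, such that every $x\in(M)_1$ with $\Delta(x)\le\theta^4$ is within $\|\cdot\|_2$-distance $\Lambda\theta$ of $Z$.*

Let $e\in Q$ be the spectral projection of $\sum_j|E_Q(x^*d_jx)|$ for the interval $[0,\theta^2]$. Then $\tau(1-e)\le\theta^2$, so $\|xe-x\|_2\le\theta$. The self-adjoint elements $q_j=E_Q((xe)^*d_j(xe))$ have norm at most $\theta^2$. Write $q_j=q_j^+-q_j^-$ for their decompositions into positive and negative parts.

Starting from $xe$, apply (4.1) successively to the $2r$ pairs
$$a=(1\mp d_j/\kappa)^{1/2},\qquad b=(\kappa q_j^\pm)^{1/2}.$$
For such a pair, $\tau(a^*d_ia)E_Q(b^*b)=\mp\delta_{ij}q_j^\pm$, so these contributions cancel the $q_j$. We obtain $y$ with $\|y\|\le\Lambda_0\theta$, where $\Lambda_0=2r\sqrt{2\kappa}$, and with $\Delta(xe+y)\le(\theta/2)^4$.

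The contraction $x'=(xe+y)/(1+\Lambda_0\theta)$ satisfies $\Delta(x')\le(\theta/2)^4$ and $\|x'-x\|_2\le(1+2\Lambda_0)\theta$. Iterating proves Fact 1, with $\Lambda=2+4\Lambda_0$.

*Fact 2. Put $t(x)=1-\|x\|_2^2$. For $x_0\in Z$ and $\beta>0$, there is a unitary $u'\in Z$ with $\|u'-x_0\|_2^2\le t(x_0)+4\beta$.*

Given $x\in Z$, take $a=\frac12(1-xx^*)^{1/2}$ and $b=(1-x^*x)^{1/2}$. Then $x+y_n$ is a contraction. Indeed, write $x=w|x|$ with $w$ unitary. We have
$$w^*(x+y_n)=|x|^{1/2}\cdot1\cdot|x|^{1/2}+(1-|x|)^{1/2}S(1-|x|)^{1/2},$$
where $S=\frac12(1+|x|)^{1/2}w^*v_n^*(1+|x|)^{1/2}$ has norm at most 1.

Also $\tau(a^*d_ja)=-\frac14\tau(x^*d_jx)=0$. So (4.1) gives $\Delta(x+y_n)\to0$ and $\|y_n\|_2\to t(x)/2$. By Fact 1, $x$ is a weak limit of elements of $Z$ whose distance to $x$ tends to $t(x)/2$.

We can thus choose $x_m\in Z$ recursively, with
$$\|x_{m+1}-x_m\|_2\ge t(x_m)/4,\qquad|\langle x_{m+1}-x_m,x_i\rangle|\le2^{-m}\beta\quad(i\le m).$$
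For $i<m$ this gives
$$\|x_m-x_i\|_2^2\le\|x_m\|_2^2-\|x_i\|_2^2+2^{2-i}\beta.$$
Hence the bounded sequence $\|x_m\|_2$ converges, and $(x_m)$ is Cauchy. Then $t(x_m)\to0$, so the limit $u'\in Z$ is unitary. The case $i=0$ gives Fact 2.

Finally, the hypothesis gives $\Delta(u)\le\theta^4$ with $\theta=(2r\eta(D,\varepsilon))^{1/4}$. Fact 1 gives $x_0\in Z$ with $\|x_0-u\|_2\le\Lambda\theta$, and so $t(x_0)\le2\Lambda\theta$. Fact 2 gives a unitary $u'\in Z$ with $\|u'-u\|_2\le\Lambda\theta+\sqrt{3\Lambda\theta}$. This is at most $\varepsilon$ if $\eta(D,\varepsilon)$ is small enough. ∎

## 5. Technical lemmas

Throughout this section, $P,Q\subset M$ are as in Theorem 1.1, $F\subset(M)_1$ is finite, and $\varepsilon>0$. We fix a finite dimensional $D\subset P$ and write $x^\circ=x-E_D(x)$.

**5.1. Definition.** A finite dimensional extension $D\subset D^+\subset P$ is *$(F,\varepsilon)$-independent* if, for all $x,y\in F$:

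(i) $\|E_{D^+}(x^\circ)\|_2\le\varepsilon$;

(ii) $\|h_{D^+}(x^\circ,y^\circ)-h_D(x^\circ,y^\circ)\|_1\le\varepsilon$;

(iii) $\|E_Q(x^*dx)\|_2\le\eta(D^+,\varepsilon)\|d\|_1$ for all $d\in D^+\ominus D$.

**5.2. Lemma.** *Let $C,D_1\subset P$ be finite dimensional algebras containing $D$, with $E_C(D_1)=D$. Put $c_x=E_C(x^\circ)$, and assume that*
$$\|h_{D_1}(c_x,c_y)-h_D(c_x,c_y)\|_1<\varepsilon,\qquad x,y\in F.\tag{5.1}$$
*Then $D\subset vD_1v^*$ is $(F,\varepsilon)$-independent for some $v\in\mathcal U(C'\cap P)$. In particular, taking $C=D$, every finite dimensional extension has an $(F,\varepsilon)$-independent conjugate.*

*Proof.* Let $(v_n)$ be generic over $C$. Since $D_1\ominus D$ is a finite dimensional subspace of $M\ominus C$, conditions (i) and (iii) hold for large $n$, by 2.5.1(c) and (a).

For (ii), write $a_n=v_nav_n^*$ and $b_n=v_nbv_n^*$ for $a,b\in D_1$. We claim that
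$$\tau\big((y^\circ)^*a_nx^\circ b_n\big)\longrightarrow\tau(c_y^*ac_xb)$$
whenever $a$ or $b$ lies in $D_1\ominus D$. If the other one lies in $D$, the left side tends to 0 by (c), and the right side is 0.

If both lie in $D_1\ominus D$, write $x^\circ=c_x+x'$ and $y^\circ=c_y+y'$, with $x',y'\perp C$, and expand. The term with $c_x$ and $c_y$ equals the right side. The mixed terms are
$$\tau\big(y'^*v_n(ac_xb)v_n^*\big)\quad\text{and}\quad\tau\big(x'v_n(bc_y^*a)v_n^*\big),$$
and they tend to 0 by (c). The last term tends to 0 by (b). This proves the claim.

The difference in (ii), transported back to $D_1\otimes D_1^{op}$, therefore converges to the difference in (5.1). ∎

**5.3. Twisted translations.** Let $C\supset D$ be a finite dimensional subalgebra of $P$, and let $G$ be an abelian group of order $q$. Take a matrix subfactor $K=\mathcal B(\ell^2G)\subset C'\cap P$, with matrix units $e_{ab}$. Take also unitaries $W_a\in(D\vee K)'\cap P$, for $a\in G$. Put
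$$W=\sum_ae_{aa}W_a,\qquad s_g=W\Big(\sum_ae_{a+g,a}\Big)W^*,\qquad D_1=D\vee\{s_g:g\in G\}.$$
The $s_g$ form a representation of $G$ that commutes with $D$, and $s_g\perp K'\cap P$ for $g\ne0$. Hence $E_C(D_1)=D$, and $D_1\simeq D\otimes\mathbb C^q$ with the uniform trace on $\mathbb C^q$.

For $c\in C$, write $c^a=W_a^*cW_a$, so that $W^*cW=\sum_ae_{aa}c^a$. For $c_1,c_2\in C$ we then have
$$\tau(c_2^*s_gc_1s_h)=\delta_{h,-g}\,\frac1q\sum_a\tau\big((c_2^{a+g})^*c_1^a\big).\tag{5.2}$$
Replacing $c_1$ by $dc_1d'$, with $d,d'\in D$, this computes all coefficients of $h_{D_1}(c_1,c_2)$. The coefficients with $g=h=0$ are those of $h_D(c_1,c_2)$.

If $N\subset P$ is amenable and contains $D_1$, then $\|E_N(s_gcs_g^*)\|_2=\|E_N(c)\|_2$ for all $g$. So
$$\|E_N(c)\|_2^2=\varphi_N(X),\qquad X=\frac1q\sum_gs_gcs_g^*\otimes\overline{s_gcs_g^*}.\tag{5.3}$$
The operator $X$ has the block diagonal form
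$$X=\operatorname{Ad}(W\otimes\overline W)\Big(\sum_{a,b}(e_{aa}\otimes\overline{e_{bb}})X_{b-a}\Big),\qquad X_t=\frac1q\sum_ac^a\otimes\overline{c^{a+t}}.\tag{5.4}$$

**5.4. Lemma.** *Assume $P$ is non-amenable. Let $C_0\supset D$ be a finite dimensional subalgebra of $P$, and let $c\in C_0\ominus D$. There is an $(F,\varepsilon)$-independent extension $D^+\simeq D\otimes\mathbb C^q$, for some $q$, such that $\|E_N(c)\|_2\le\varepsilon$ for every amenable $N$ with $D^+\subset N\subset P$.*

*Proof.* Take a hyperfinite subfactor $R_0$ with $C_0\subset R_0\subset P$. By (2.1), there is a partition of unity $e_1,\dots,e_n\in D'\cap R_0$ such that the map $\Phi(z)=\sum_ie_ize_i$ satisfies
$$\|\Phi(c)\|_2<\varepsilon/4,\qquad\|\Phi(E_{R_0}(x^\circ))\|_2<\varepsilon/4\quad(x\in F).$$
By Lemma 2.1.1 and a small perturbation inside $D'\cap R_0$, we may assume that the $e_i$ lie in a finite dimensional algebra $C$ with $C_0\subset C\subset R_0$. Since $\Phi$ commutes with $E_C$, we have $\|\Phi(c_x)\|_2<\varepsilon/4$ for $x\in F$.

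Choose $\delta>0$ with $n^2\delta\|c\|\le\varepsilon/2$. Let $k=k(\delta)$ be given by Theorem 1.4, and put $G=(\mathbb Z/k\mathbb Z)^n$. In $C'\cap P$, choose commuting matrix subfactors $K=\mathcal B(\ell^2G)$ and $K_1$. We take $K_1$ large enough to contain commuting, independent, trace zero symmetries $z_{i,a}$, for $1\le i\le n$ and $a\in G$.

The algebra $(C\vee K\vee K_1)'\cap P$ is a finite direct sum of non-amenable II₁ factors. It therefore contains unitaries $w_l$, $l\in\mathbb Z/k\mathbb Z$, such that $T=k^{-1}\sum_lw_l\otimes\overline{w_l}$ has norm at most $\delta$. Apply 5.3 with
$$W_a=\sum_ie_i\,w_{a_i}z_{i,a},\qquad a=(a_1,\dots,a_n)\in G.$$
For $c_1\in C$ we have
$$c_1^a=\sum_{i,j}e_ic_1e_j\,w_{a_i}^*w_{a_j}\,z_{i,a}z_{j,a}.$$

We first check (5.1). If $i\ne j$ and $a\ne b$, then $\tau(z_{i,a}z_{j,a}z_{i',b}z_{j',b})=0$ for all $i',j'$. So if $\Phi(c_1)=0$, then $\tau((c_2^b)^*c_1^a)=0$ for every $c_2\in C$ and all $a\ne b$. The kernel of $\Phi$ is a $D$-bimodule, so (5.2) gives $h_{D_1}(c_1,c_2)=h_D(c_1,c_2)$. Apply this to $c_1=c_x-\Phi(c_x)$. By (2.4), the left side of (5.1) is at most $2\|\Phi(c_x)\|_2<\varepsilon$.

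Now let $N\subset P$ be amenable and contain $D_1$. Fix $i\ne j$, and apply (5.3) and (5.4) to $c_{ij}=e_ice_j$. By (2.2), $\|X_t\|\le\|X_0\|$ for all $t$, so $\|E_N(c_{ij})\|_2^2\le\|X_0\|$. Here
$$X_0=(c_{ij}\otimes\overline{c_{ij}})\cdot\frac1q\sum_a(u_a\otimes\overline{u_a})(\zeta_a\otimes\overline{\zeta_a}),\qquad u_a=w_{a_i}^*w_{a_j},\quad\zeta_a=z_{i,a}z_{j,a}.$$
The symmetries $\zeta_a\otimes\overline{\zeta_a}$ commute with each other and with all the $u_b\otimes\overline{u_b}$. The average above is thus a direct sum of operators $q^{-1}\sum_a\pm u_a\otimes\overline{u_a}$. By (2.2), each of them has norm at most
$$\Big\|\frac1q\sum_au_a\otimes\overline{u_a}\Big\|=\|T^*T\|\le\delta^2.$$
Hence $\|E_N(c_{ij})\|_2\le\delta\|c\|$, and $\|E_N(c)\|_2\le\varepsilon/4+n^2\delta\|c\|\le\varepsilon$.

Let $D^+=vD_1v^*$, with $v$ given by Lemma 5.2. Since $v$ commutes with $c$, the same estimate holds for amenable algebras containing $D^+$. ∎

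**5.5. Lemma.** *Assume $P$ is amenable. Let $D\subset C_0\subset P$ be matrix subfactors, and let $c\in C_0\ominus D$. There is an $(F,\varepsilon)$-independent extension $D^+\simeq D\otimes\mathbb C^q$, for some $q$, such that*
$$\|E_N(c)\|_2^2\le\|c\|_2^2\,\varphi_N(p_{C_0})+\varepsilon\qquad\text{whenever }D^+\subset N\subset P.$$

*Proof.* Take a matrix subfactor $C=D\otimes L$ containing $C_0$, with $L\simeq\mathbb M_n(\mathbb C)$ and $n$ large. Apply 5.3 with $G=\mathbb Z/q\mathbb Z$, for odd $q$, and with independent Haar distributed unitaries $W_a\in L$.

The adjoint representation of $\mathcal U(L)$ on $L\ominus\mathbb C$ is irreducible. For $c_1,c_2\in C\ominus D$ and $a\ne b$, Schur orthogonality gives
$$\mathbb E\,c_1^a=0,\qquad\mathbb E\,\big|\tau((c_2^b)^*c_1^a)\big|^2\le\frac{\|c_1\|_2^2\|c_2\|_2^2}{n^2-1}.$$
For fixed $g\ne0$, the pairs $\{a,a+g\}$ are distinct because $q$ is odd. So the $q$ random terms in (5.2) are mutually orthogonal. Using an orthonormal basis of $D$ made of unitaries, we get
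$$\mathbb E\,\|h_{D_1}(c_x,c_y)-h_D(c_x,c_y)\|_2^2\le\frac{(\dim D)^2}{n^2-1}.$$
Fix $n$ so large that (5.1) holds with probability at least $1/2$, for every odd $q$.

Next, $\mathbb EX_t=0$ for $t\ne0$, while $Y=\mathbb EX_0$ commutes with $w\otimes\overline w$ for all $w\in\mathcal U(L)$. Each $X_t$ lies in the fixed finite dimensional space $C\otimes\overline C$, and changing one $W_a$ changes it by at most $4\|c\|^2/q$. By the bounded differences inequality [Mc89], the probability that $\|X_t-\mathbb EX_t\|>\varepsilon$ is exponentially small in $q$, uniformly in $t$.

For large $q$, we can therefore choose the $W_a$ so that (5.1) holds and $\|X_t-\mathbb EX_t\|\le\varepsilon$ for all $t$. By (5.4),
$$\|X-\Pi Y\|\le\varepsilon,\qquad\Pi=\sum_ae_{aa}\otimes\overline{e_{aa}}.$$
Schur orthogonality and 2.3 give
$$p_DYp_D=\|c\|_2^2\,p_D\,\frac{n^2p_L-1}{n^2-1}\le\|c\|_2^2\,p_C\le\|c\|_2^2\,p_{C_0}.$$
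The projection $\Pi$ commutes with $C\otimes\overline C$, and $\varphi_N(p_D)=1$. So (5.3) yields the required inequality for $N\supset D_1$. Conjugating by the unitary $v\in C'\cap P$ of Lemma 5.2 changes neither $c$ nor $p_{C_0}$. ∎

## 6. Coarse maximal embeddings

*Proof of Theorem 1.1.* We may assume $\varepsilon\le1$. Put $\varepsilon_n=2^{-n-2}\varepsilon$. Fix $\|\cdot\|_2$-dense sequences $(x_n)\subset(M)_1$ and $(b_n)\subset(B)_1$, with $x_0=1$. Fix also $(y_n)\subset(P)_1$ such that every element of $(P)_1$ is an accumulation point of the terms with odd index.

**The construction.** We construct increasing finite dimensional algebras $B_n\subset B$, compatible trace preserving isomorphisms $B_n\simeq D_n\subset P$, increasing finite sets $F_n\subset(M)_1$, and unitaries $u_n\in M$. We start from $B_0=\mathbb C$ and $u_0=1$, and require that
$$D_n\subset D_{n+1}\text{ is }(F_n,\varepsilon_n)\text{-independent},\qquad u_n^*D_nu_n\perp Q,\qquad\|u_{n+1}-u_n\|_2\le\varepsilon_n.$$
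Write $x^{(n)}=x-E_{D_n}(x)$.

Suppose $D_n$ and $u_n$ are given. Take orthonormal trace zero unitaries $g_1,\dots,g_n\in P$, and conjugate them by a sequence in $P$ that is generic over $\mathbb C$. By 2.5.1(b) and (c), the conjugates $t_i$ satisfy $E_{D_n}(t_i)\to0$ and $\tau(t_j^*at_ib)\to\delta_{ij}\tau(a)\tau(b)$ for $a,b\in D_n$. So there are unitaries $t_{n,1},\dots,t_{n,n}\in P$ with
$$\big\|h_{D_n}(t_{n,i}^{(n)},t_{n,j}^{(n)})-\delta_{ij}1\big\|_1\le2^{-n}.\tag{6.1}$$
Let $F_n=F_{n-1}\cup\{x_n,u_n,t_{n,1},\dots,t_{n,n}\}$, with $F_{-1}=\emptyset$.

If $n$ is even, use Lemma 2.1.1 to choose a finite dimensional $B_{n+1}\supset B_n$ that contains $b_0,\dots,b_n$ up to $\varepsilon_n$ in $\|\cdot\|_2$. When $P$ is amenable and $B\simeq R$, choose $B_{n+1}$ to be a matrix factor. This is possible because $B_n$ is then of the form $\mathbb M_r(\mathbb C)\otimes\mathbb C^q$, with uniform trace. Extend the embedding to $B_{n+1}$, and make the extension independent by Lemma 5.2.

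If $n$ is odd, there are three cases.

- If $P$ is non-amenable, choose a finite dimensional $C_n$, with $D_n\subset C_n\subset P$, for which $\|y_n-E_{C_n}(y_n)\|_2$ is within $\varepsilon_n$ of its infimum over all such algebras.
- If $P$ is amenable and $B\simeq R$, choose a matrix subfactor $C_n\supset D_n$ of $P$ that contains $y_0,\dots,y_n$ up to $\varepsilon_n$.
- Otherwise, put $B_{n+1}=B_n$ and $D_{n+1}=D_n$.

In the first two cases, apply Lemma 5.4 or Lemma 5.5, respectively, to $D_n\subset C_n$, $F_n$, $\varepsilon_n$ and
$$c_n=E_{C_n}(y_n)-E_{D_n}(y_n).$$
This gives $D_{n+1}\simeq D_n\otimes\mathbb C^q$. As $B$ is diffuse, $B_n$ extends to a copy $B_{n+1}$ of $B_n\otimes\mathbb C^q$ in $B$, which we identify with $D_{n+1}$.

It remains to choose $u_{n+1}$. For $d\in D_{n+1}\ominus\mathbb C$, the relation $u_n^*D_nu_n\perp Q$ gives $E_Q(u_n^*du_n)=E_Q(u_n^*d^{(n)}u_n)$. Since $u_n\in F_n$, condition 5.1(iii) bounds the $\|\cdot\|_2$-norm of this element by $2\eta(D_{n+1},\varepsilon_n)\|d\|_1$. Lemma 4.1 provides $u_{n+1}$.

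The even steps ensure that $\bigcup B_n$ generates $B$. We identify $B$ with $(\bigcup D_n)''\subset P$.

**Proof of 1°.** Put $\mathcal B=B\overline\otimes B^{op}$, and let $x,y\in F_m$. For $n\ge m$, condition 5.1(i) gives $\|x^{(n+1)}-x^{(n)}\|_2\le\varepsilon_n$, and similarly for $y$. Together with 5.1(ii) and (2.4), this yields
$$\big\|h_{D_{n+1}}(x^{(n+1)},y^{(n+1)})-h_{D_n}(x^{(n)},y^{(n)})\big\|_1\le3\varepsilon_n.$$
These densities therefore converge to some $H(x,y)\in L^1\mathcal B$. With $\xi_x=x-E_B(x)$, we obtain
$$\tau(\xi_y^*a\,\xi_xb)=\tilde\tau\big(H(x,y)(a\otimes b^{op})\big).$$
This holds first for $a,b\in\bigcup D_n$, and then for all $a,b\in B$ by separate normality. Thus a total set of vectors in $L^2M\ominus L^2B$ implements normal functionals on $\mathcal B$. So $B$ is coarse.

By (6.1), $\|H(t_{n,i},t_{n,j})-\delta_{ij}1\|_1\to0$ as $n\to\infty$, for fixed $i,j$. In particular $t_{n,1}\notin B$ for large $n$, so $B\ne P$.

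Suppose the multiplicity is not infinite everywhere. Then there are a nonzero central projection $z\in\mathcal B$ and an integer $r$ such that $z(L^2M\ominus L^2B)$ embeds into $(L^2\mathcal Bz)^{\oplus r}$. The matrix $(zH(t_{n,i},t_{n,j}))_{i,j\le r+1}$ then has the form $\Xi\Xi^*$, where $\Xi$ is an $(r+1)\times r$ matrix over $L^2\mathcal Bz$. Its support has trace at most $r\tilde\tau(z)$ for $\operatorname{Tr}\otimes\tilde\tau$. Its $L^1$-distance to $1_{r+1}\otimes z$ is therefore at least $\tilde\tau(z)$, which is a contradiction for large $n$. Hence $L^2M\ominus L^2B\simeq(L^2\mathcal B)^{\oplus\infty}$.

Finally, let $x\in F_m$. By 5.1(iii) and $\eta(D_{n+1},\varepsilon_n)\le\varepsilon_n/\dim D_{n+1}$, the map $b\mapsto E_Q(x^*bx)$ has Hilbert–Schmidt norm at most $\varepsilon_n$ on $D_{n+1}\ominus D_n$, for all $n\ge m$. It is thus Hilbert–Schmidt from $L^2B$ to $L^2Q$. So the vector functional of $x$ has a density in $L^2(B\overline\otimes Q^{op})$. These vectors are total in $L^2M$, so $B,Q$ is a coarse pair.

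**Proof of 2°.** Write $b\in B\ominus\mathbb C$ as $\sum_nd_n$, where $d_n=E_{D_{n+1}}(b)-E_{D_n}(b)$. Since $1\in F_0$ and $\|d_n\|_1\le2\|b\|_1$, condition 5.1(iii) gives
$$\|E_Q(b)\|_2\le2\sum_n\varepsilon_n\|b\|_1=\varepsilon\|b\|_1.$$
The $u_n$ converge in $\|\cdot\|_2$ to a unitary $u$ with $\|u-1\|_2\le\varepsilon$. We have $u^*D_nu\perp Q$ for every $n$, and hence $u^*Bu\perp Q$.

**Proof of 3°.** Let $N\subset P$ be an amenable algebra that strictly contains $B$. Choose $0\ne x\in(N\ominus B)_1$, and a sequence of odd indices $n\to\infty$ along which $y_n\to x$. All limits below are along this sequence. Since $x\perp D_n$, we have $E_{D_n}(y_n)\to0$.

Suppose $P$ is non-amenable. By Lemma 2.1.1, applied to $D_n\subset N$, the infimum used to choose $C_n$ is at most $\|y_n-x\|_2$. Hence $c_n\to x$, and
$$\|E_N(c_n)\|_2\to\|x\|_2>0.$$
But $D_{n+1}\subset N$, so Lemma 5.4 gives $\|E_N(c_n)\|_2\le\varepsilon_n$. This is a contradiction, so $B$ is maximal amenable in $P$.

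Suppose $P$ is amenable and $B\simeq R$. Then every intermediate algebra is amenable. Again $c_n\to x$, so Lemma 5.5 gives $\varphi_N(p_{C_n})\to1$. For $w\in\mathcal U(C_n)$, the unitary $w\otimes\overline w$ acts as the identity on the range of $p_{C_n}$. Therefore
$$\|E_N(w)\|_2^2=\varphi_N(w\otimes\overline w)\ge2\varphi_N(p_{C_n})-1.$$
By convexity, $\|w-E_N(w)\|_2\to0$ uniformly for $w\in(C_n)_1$. Since $E_{C_n}(y_m)\to y_m$ for every $m$, we conclude that $N=P$. ∎

*Proof of Corollaries 1.2 and 1.3.* Take $P=M$ in Theorem 1.1.

For 1.2, take $Q=\mathbb C$. The case $B=L^\infty[0,1]$ gives an abelian maximal amenable subalgebra. It is a MASA, and a self-adjoint generator of it lies in no hyperfinite subfactor.

For 1.3, take $B=R$ and replace it by $u^*Ru$. When $P=M$, properties 1° and 3° are invariant under unitary conjugacy. The last assertion follows because the von Neumann algebra of a countable amenable group embeds into $R$. ∎

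**6.1. Remarks.** 1° When $P\ne M$, the unitary $u$ in 1.1.2° cannot always be dispensed with. Let $M=P*A$, with $A$ diffuse abelian. Choose nonzero orthogonal projections $f_n\in A$, and self-adjoint elements $a_n\in P\ominus\mathbb C$ that are total in $L^2P\ominus\mathbb C$. The elements $f_na_nf_n$ generate an abelian algebra $Q$, so $P\not\prec_MQ$. By freeness, $E_P(f_na_nf_n)=\tau(f_n)^2a_n$. Hence no nonzero element of $P$ is orthogonal to $Q$.

2° The second assertion of 1.1.3° requires $B$ to be a factor. A nontrivial central projection $p\in B$ gives the algebra $pPp+(1-p)P(1-p)$, which lies strictly between a coarse $B$ and $P$.

3° For non-amenable $P\ne M$, we have proved maximal amenability in $P$ only. We do not know whether $B\subset P$ can be made maximal amenable in $M$. We also do not know whether $B$ can be chosen to contain every amenable algebra that it intersects diffusely.
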